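\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}

\title[Scattering by random $\ell^q$ potentials]{Sharp $\ell^q$ thresholds for scattering by random potentials on the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider discrete Schr\"odinger operators on $\Z^d$, $d\ge2$, with potential $v_x\omega_x$, where the $\omega_x$ are independent and centred and $v\in\ell^q$ is arbitrary. We show that the wave operators exist almost surely if $q<2d$, and that they need not exist if $q>2d$. Completeness has a different threshold. It can fail for every $q>d+1$, because a random potential can act as a waveguide, and in dimensions two and three it holds for every $q<d+1$. On $\Z^3$ the critical exponents are therefore $6$ and $4$; the best previous exponent was $7/2$ for both problems. The main tool is a comparison with a dissipative operator, which uses neither the Born series nor Fourier restriction.
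\end{abstract}

\maketitle

\section{Introduction and main results}

The aim of this paper is to determine how slowly a random potential on $\Z^d$, $d\ge 2$, may decay in the scale of $\ell^q$ spaces before scattering theory breaks down. Let
\[
(H_0u)(x)=d\,u(x)-\frac12\sum_{|e|=1}u(x+e),
\]
which is the Fourier multiplier with symbol $p(\xi)=\sum_{j}(1-\cos\xi_j)$. We study
\[
H=H_0+V\quad\text{on }\ell^2(\Z^d),\qquad V(x)=v_x\omega_x .
\]
Here $v\ge0$ is a deterministic envelope, and the $\omega_x$ are independent real random variables with
\begin{equation}\label{eq:omega}
\EE\,\omega_x=0,\qquad \EE\,\omega_x^2=1,\qquad \sup_x\EE|\omega_x|^k<\infty\quad\text{for all }k.
\end{equation}
Random signs and standard Gaussians are the main examples. The wave operators are $W_\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_0}$. They are called complete if their range is the absolutely continuous subspace of $H$.

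For $v_x\lesssim\langle x\rangle^{-\alpha}$, Bourgain \cite{B1,B2} proved existence and completeness on $\Z^2$ for all $\alpha>1/2$; see Denisov \cite{De} for the absolutely continuous spectrum of a related model on $\R^3$. In terms of summability, the power $1/2$ corresponds to $q=2d$. Much less is known if only $v\in\ell^q$ is assumed. The Born series is then controlled by the Stein--Tomas inequality for the level sets of $p$. This led Bourgain \cite{B2} to the condition $\langle x\rangle^\epsilon v\in\ell^3(\Z^2)$. Cuenin--Schippa \cite{CS} used the sharp Fourier decay of the level sets in three dimensions (see also Taira \cite{Ta}) to treat $\langle x\rangle^\epsilon v\in\ell^{7/2}(\Z^3)$, as well as deterministic $V\in\ell^{7/4}(\Z^3)$. The corresponding resolvent estimates for $d\ge4$ are due to Chen \cite{Ch}. The restriction estimates behind these results are sharp, and no hypersurface allows one to go beyond $q=d+1$ in this way. Recent progress on non-decaying potentials at weak disorder \cite{BDH,OAI} concerns homogeneous media, and does not address rough envelopes or wave operators.

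We avoid the Born series by comparing $H$ with an absorbing medium. For $\im z>0$ we write
\begin{gather*}
R_0=(H_0-z)^{-1},\qquad R=(H-z)^{-1},\\
g=R_0(0,0),\qquad M=(H_0-gv^2-z)^{-1}.
\end{gather*}
We denote the $\ell^2$ norm by $\|\cdot\|$, and put $f\cdot h=\sum_xf(x)h(x)$. Our first result says that $R$ is close to $M$ whenever point sources are unlikely to be scattered. The operator norm of $vR_0v$ may be arbitrarily large.

\begin{theorem}\label{thm:resolvent}
Let $K\ge1$, $m\in\N$ and $\varepsilon>0$. There is $\kappa>0$, depending only on $K,m,\varepsilon$ and the moments in \eqref{eq:omega}, with the following property. Let $\im z>0$, and suppose that
\begin{equation}\label{eq:sites}
\im g\ge K^{-1},\qquad \|R_0\delta_0\|_\infty\le K,\qquad \sum_{x\in\Z^d}\|vR_0\delta_x\|^{2m}\le\kappa .
\end{equation}
Let $(f_k)$ be a finite or countable family of deterministic vectors in $\ell^2(\Z^d)$ with
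\begin{equation}\label{eq:tests}
\sup_k\|Mf_k\|_\infty\le K,\qquad \sum_k\|vMf_k\|^{2m}\le\kappa .
\end{equation}
Then, with probability at least $1-\varepsilon$,
\begin{equation}\label{eq:conclusion}
|f\cdot(R-M)h|\le\varepsilon\qquad\text{for all }f,h\in\{f_k\}_k\cup\{\delta_x\}_{x\in\Z^d}.
\end{equation}
The same holds with $R_0$ in place of $M$ in both \eqref{eq:tests} and \eqref{eq:conclusion}.
\end{theorem}

The self-energy $gv^2$ is the leading term of the coherent potential approximation \cite{So}, and is used for the Anderson model in \cite{BDH}. The proof exchanges absorption for randomness along a Markov process. This idea is borrowed from the characteristic flows of random matrix theory, see e.g.\ von Soosten--Warzel \cite{vSW}. Here the sites are revealed at Poisson times, and the point is that the absorbed flux is then a Lyapunov function.

As a first application, we find the critical exponent for existence in every dimension.

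\begin{theorem}\label{thm:existence}
Let $d\ge2$.
\begin{enumerate}
\item If $v\in\ell^q(\Z^d)$ for some $q<2d$, then almost surely $W_\pm$ exist. In particular, $\sigma_{\rm ac}(H)=[0,2d]$.
\item If the $\omega_x$ are Gaussian, there is $v\in\bigcap_{q>2d}\ell^q(\Z^d)$ such that almost surely $W_\pm$ do not exist.
\end{enumerate}
\end{theorem}

In view of Bourgain's theorem for power decay, one might expect completeness in the same range. This is false.

\begin{theorem}\label{thm:incomplete}
Let $d\ge2$ and $q>d+1$. For any $(\omega_x)$ satisfying \eqref{eq:omega} there is $v\in\ell^q(\Z^d)$, of arbitrarily small norm, such that almost surely $W_\pm$ exist and are not complete.
\end{theorem}

In the example, $v$ is concentrated on the wall of a roughly parabolic tube. An absorbing wall reflects almost perfectly at grazing incidence. By Theorem \ref{thm:resolvent} so does a random wall, and the tube carries a wave to infinity. For deterministic potentials, additional channels in parabolic regions were discovered by Yafaev \cite{Ya}.

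Our last result shows that $d+1$ is the exact threshold in the dimensions considered in \cite{B2,CS}.

\begin{theorem}\label{thm:complete}
The wave operators exist and are complete in each of the following cases:
\begin{enumerate}
\item almost surely, if $d\in\{2,3\}$ and $v\in\ell^q(\Z^d)$ for some $q<d+1$;
\item if $d=3$ and $V$ is a deterministic real potential in $\ell^{q/2}(\Z^3)$ for some $q<4$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $d=2$ this is a slight extension of \cite{B2}. For $d=3$ it raises the exponents $7/2$ and $7/4$ of \cite{CS} to $4$ and $2$. The gain comes from an average in the energy, after which the folds and cusps of the Gauss map cost only a logarithm (Lemma \ref{lem:averaged}).
\end{remark}

\begin{remark}
We do not decide the endpoints $q=2d$ and $q=d+1$, nor the threshold for completeness when $d\ge4$. We also make no claim about the singular spectrum.
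\end{remark}

\section{Preliminaries}

This section collects the deterministic estimates. Inner products are antilinear in the first argument, and $f_t=e^{-itH_0}f$ for $t\in\R$.

\begin{lemma}\label{lem:pointwise}
Let $\hat f\in C^\infty(\T^d)$ vanish near the critical points of $p$, and let $\mu_E$ be the measure $\hat f\,|\nabla p|^{-1}d\sigma$ on $\{p=E\}$. Suppose that $|\mu_E^\vee(x)|\lesssim\langle x\rangle^{-\alpha}$ uniformly in $E$. Then, for $T\in\R$ and $\im z>0$,
\[
|(R_0(z)f_T)(x)|\lesssim D^{-\alpha}\log D,\qquad D=2+|x|+\max(T,0).
\]
\end{lemma}

\begin{proof}
We have $R_0(z)f_T=i\int_T^\infty e^{i(t-T)z}f_t\,dt$. By non-stationary phase, $f_t(x)$ decays rapidly in $|t|+|x|$ unless $C^{-1}|x|\le|t|\le C|x|$. The remaining $t\ge T$ form at most two intervals of length $O(|x|)$, and there are none if $T>C|x|$. On each of them we insert $f_t=\int e^{-itE}\mu_E^\vee\,dE$. The integral in $t$ is $O(\min(|x|,|z-E|^{-1}))$, and integration in $E$ gives the logarithm.
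\end{proof}

Call a compact interval $J\subset(0,2d)$ \emph{admissible} if $J\subset(0,1)$, or if $d=2$ and $2\notin J$, or if $d=3$ and $2,3,4\notin J$. Let $\chi\in C_c^\infty$ equal one near $J$ and be supported in a slightly larger admissible interval. Then Lemma \ref{lem:pointwise} applies to $f=\chi(H_0)\delta_0$ with $\alpha=1/2$. Indeed, in the first two cases the level sets have non-vanishing Gaussian curvature, and in the third case one can even take $\alpha=3/4$ by \cite[Section 4.3]{CS} or \cite{Ta}. For $\re z\in J$, the symbol of $(1-\chi(H_0))R_0(z)$ is uniformly smooth in $(\xi,z)$, so this part is harmless in what follows.

We also use the formula
\[
U_t(x):=(e^{-itH_0}\delta_0)(x)=e^{-itd}\prod_{j}i^{|x_j|}J_{|x_j|}(t).
\]
For $T\ge2$, $T/2\le t\le4T$ and $n\ge0$, put
\[
b_n(t)=T^{-1/3}\langle T^{-1/3}(t-n)\rangle^{-1/4},\qquad e_n(t)=\langle T^{-1/3}(t-n)\rangle^{-3/2}.
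\]
The uniform asymptotics of Bessel functions \cite[Chapters 6 and 11]{Ol} give
\begin{equation}\label{eq:debye}
J_n(t)=\one_{t\ge n+T^{1/3}}\sqrt{2/\pi}\,\frac{\cos\phi_n(t)}{(t^2-n^2)^{1/4}}+O(b_n(t)e_n(t)),
\end{equation}
where $\phi_n'(t)=\sqrt{1-n^2/t^2}$. In particular $|J_n|\lesssim b_n$.

\begin{lemma}\label{lem:green}
Let $r>2d/(d-1)$. For almost every $E\in(0,2d)$,
\[
\sup_{0<\eta\le1}\|R_0(E+i\eta)\delta_0\|_r<\infty,\qquad \inf_{0<\eta\le1}\im g(E+i\eta)>0 .
\]
\end{lemma}

\begin{proof}
The second bound holds at all regular values of $p$, where the density of states is continuous and positive. For $d=2$ the first follows from Lemma \ref{lem:pointwise}. Let $d\ge3$, $\theta=1/(d-1)$ and $r_0=2+2\theta\le3$. For dyadic $T\ge2$ let $G_T(x,E)=\int_T^{2T}e^{itE}U_t(x)\,dt$. We claim that
\begin{equation}\label{eq:GT}
\|G_T\|_{L^\infty}\lesssim T^{-1/2},\qquad \|G_T\|_{L^{r_0}(\Z^d\times\R)}\lesssim(\log T)^C .
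\end{equation}
Then $\sum_TG_T$ converges in $L^r(\Z^d\times\R)$, and the contribution of $0\le t\le2$ lies in the same space. Hence $R_0(z)\delta_0$ is the Poisson integral of a function in $L^r(\R;\ell^r)$, and the maximal theorem concludes the proof.

The first bound in \eqref{eq:GT} follows from $\int_T^{2T}b_n^3\,dt\lesssim T^{-1/2}$. For the second we may assume $|x_j|\le4T$, since $|J_n(t)|\le(t/2)^n/n!$. Note that
\begin{equation}\label{eq:bsum}
\sum_{n\le4T}b_n(t)^{r_0}\lesssim T^{-\theta},\qquad 1+\theta-d\theta=0 .
\end{equation}
Insert \eqref{eq:debye} and expand the product. Let $A=\prod_jb_{|x_j|}$. A term containing an error factor is $O(e_nA)$ for some $n$. By the Hausdorff--Young and H\"older inequalities, its contribution to $\int|G_T|^{r_0}dE$ is $O(T^{2\theta/3}\int A^{r_0}dt)$. The sum over $x$ is bounded by \eqref{eq:bsum}.

The other terms have a monotone amplitude comparable to $A$, on the interval where $t\ge\max_j|x_j|+T^{1/3}$, and a phase $\Phi$ with
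\[
t\Phi''(t)=\sum_j\pm\nu(|x_j|/t),\qquad \nu(s)=s^2(1-s^2)^{-1/2}.
\]
Since $\Phi''$ is bounded and semialgebraic of bounded complexity, the interval splits into $O(\log^2T)$ subintervals on which both $A$ and $T^{-2}+|\Phi''|$ vary by a bounded factor. On each of these we use van der Corput's lemma in $L^\infty(dE)$ and Plancherel's theorem in $L^2(dE)$. The contribution to $\int|G_T|^{r_0}dE$ is therefore at most
\[
C(\log T)^C\,T^\theta\int A^{r_0}\,(T^{-1}+|t\Phi''|)^{-\theta}\,dt .
\]
We sum first in $x_1$. By \eqref{eq:bsum}, it is enough to show that, uniformly in $y\in\R$,
\[
\sum_{0\le n\le t-T^{1/3}}(1-n/t)^{-3/4}\big(T^{-1}+|\nu(n/t)-y|\big)^{-\theta}\lesssim T\log T .
\]
Since $\nu'(s)\ge2s$, we have $|\nu(n/t)-y|\ge(n-n_0)^2/t^2$ for some $n_0\in\R$. This settles the range $n\le t/2$. On a dyadic block $1-n/t\sim u$ with $T^{-2/3}\lesssim u\le1/2$, we have $\nu'\sim u^{-3/2}$. The block contributes $O(u^{-3/4}(T^\theta+uT))=O(T)$.
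\end{proof}

\begin{lemma}\label{lem:averaged}
Let $J$ be admissible. For $z,z'\in J+i(0,2]$,
\begin{equation}\label{eq:holder}
\begin{gathered}
\|R_0(z)\delta_0\|_\infty\lesssim1,\qquad \|(R_0(z)-R_0(z'))\delta_0\|_\infty\lesssim|z-z'|^{1/7},\\
\|R_0(z)\|_{\ell^{4/3}\to\ell^4}\lesssim(\im z)^{-1/3}.
\end{gathered}
\end{equation}
If $d\in\{2,3\}$ and $\Lambda\subset\Z^d$ has at most $N$ elements, $N\ge2$, then
\begin{equation}\label{eq:averaged}
\Big\|\sup_{0<s\le1}\|\one_\Lambda R_0(E+is)\one_\Lambda\|\Big\|_{L^2(J,dE)}\lesssim N^{\frac2{d+1}}\log N .
\end{equation}
\end{lemma}

\begin{proof}
Let $f=\chi(H_0)\delta_0$ and split
\begin{equation}\label{eq:split}
R_0(z)f=i\int_0^Te^{itz}f_t\,dt+e^{iTz}R_0(z)f_T .
\end{equation}
In $\ell^\infty$, the first term has Lipschitz constant $O(T^2)$ in $z$, and the second is $O(\langle T\rangle^{-1/3}e^{-T\im z})$ by Lemma \ref{lem:pointwise}. This gives the first two bounds in \eqref{eq:holder}. By interpolation with the trivial $\ell^2$ bound, convolution with $\int_T^{2T}e^{itz}f_t\,dt$ has norm $O(T^{1/3}e^{-T\im z})$ from $\ell^{4/3}$ to $\ell^4$. Summing in $T$ gives the third.

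For \eqref{eq:averaged} we claim that
\begin{equation}\label{eq:L2time}
\sup_x\int_T^{2T}|f_t(x)|^2dt\lesssim T^{1-d}\log T,\qquad T\ge2 .
\end{equation}
We may assume $|x|\sim T$. For $d=2$ use Plancherel's theorem and $|\mu_E^\vee(x)|\lesssim T^{-1/2}$. Let $d=3$. If $\nabla p(\xi)\in\{\pm1\}^3$ then $p(\xi)=3$. Hence $f_t(x)$ decays rapidly when $x/t$ is close to $\{\pm1\}^3$. Otherwise $b_{|x_j|}(t)\lesssim T^{-1/2}$ for some $j$. Since $f_t$ is the convolution in $t$ of $U_t$ with a Schwartz function, $|f_t(x)|\lesssim\prod_jb_{|x_j|}(t)$. Now \eqref{eq:L2time} follows from $\int_T^{2T}b_n^4\,dt\lesssim T^{-1}\log T$.

The first term in \eqref{eq:split} defines a convolution operator of norm $O(T)$. The second is the Poisson integral of $i\int_T^\infty e^{itE}f_t\,dt$. We estimate its compression to $\Lambda$ in the Hilbert--Schmidt norm. By \eqref{eq:L2time} and the maximal theorem, the left side of \eqref{eq:averaged} is $O(T+NT^{(1-d)/2}\log T)$. Take $T=2N^{2/(d+1)}$.
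\end{proof}

The next lemma is our substitute for the Stein--Tomas inequality.

\begin{lemma}\label{lem:dissipative}
Suppose that $\im z>0$, $\im g\ge K^{-1}$ and $|g|\le K$. Let $Q$ and $w$ be bounded real functions and $G=(H_0+Q-gw^2-z)^{-1}$. Then $G(x,y)=G(y,x)$ and $\|wGw\|\le K$. Moreover,
\begin{equation}\label{eq:MR0}
\begin{gathered}
\|vMf\|\le(1+K^2)\|vR_0f\|,\\
|f\cdot(M-R_0)h|\le K(1+K^2)\|vR_0f\|\,\|vR_0h\| .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The matrix $G^{-1}$ is symmetric. If $u=Gwh$, then $K^{-1}\|wu\|^2\le-\im\langle u,G^{-1}u\rangle\le\|wu\|\|h\|$. The bounds \eqref{eq:MR0} follow from $M=R_0+gMv^2R_0$.
\end{proof}

We record two more tools. For fixed $E\in(0,2d)$ let $P_s=(\im R_0(E+is))^{1/2}$. Comparing symbols, we see that $P_1$ is invertible and that
\begin{equation}\label{eq:dyadic}
|R_0(E+is)|\le C\sum_{s'\in[s/2,1]\text{ dyadic}}P_{s'}^2,\qquad 0<s\le1 .
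\end{equation}
Next, let $A_1,\dots,A_N$ be operators of rank one, and put
\[
\varsigma^2=\max\Big(\big\|\sum A_iA_i^*\big\|,\big\|\sum A_i^*A_i\big\|\Big).
\]
If the $\gamma_i$ are independent signs or standard Gaussians, then \cite[Theorem 4.1.1]{Tr} gives
\begin{equation}\label{eq:khintchine}
\EE\Big\|\sum\gamma_iA_i\Big\|\le\varsigma\sqrt{2\log2N},\qquad \PP\Big(\Big\|\sum\gamma_iA_i\Big\|\ge t\Big)\le2Ne^{-t^2/2\varsigma^2}.
\end{equation}

\section{Proof of the resolvent estimate}

We prove Theorem \ref{thm:resolvent}. By \eqref{eq:MR0}, the version with $R_0$ follows from the version with $M$. In this section, $C$ depends only on $K$, $m$ and the moments in \eqref{eq:omega}. We may assume that $\varepsilon$ is small in terms of these, and we choose $\kappa$ last. Let $\mathcal F$ be the family consisting of the $f_k$ and the $\delta_x$.

\subsection*{Reductions}
Since $|g|v_x\le\|vR_0\delta_x\|$, we have $\sum_xv_x^{2m}\le C\kappa$. Thus $v\le\varepsilon$, and both $v$ and (almost surely) $V$ tend to zero at infinity. It suffices to treat finitely many $f_k$. We may then also assume that $v$ has finite support: the truncations of $v$ satisfy \eqref{eq:sites}, and the corresponding $M$ and $R$ converge in norm.

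Replace $\omega_x$ by $\omega_x\one(|\omega_x|\le v_x^{-1/2})$. This changes $V$ with probability at most $C\sum v_x^{2m}\le C\kappa$. From now on
\begin{equation}\label{eq:trunc}
|V(x)|\le v_x^{1/2},\qquad \EE\,\omega_x=O(v_x^2),\qquad \EE\,\omega_x^2=1+O(v_x).
\end{equation}
By \eqref{eq:MR0} and the hypotheses,
\begin{equation}\label{eq:initial}
\sum_{f\in\mathcal F}\|vMf\|^{2m}\le C\kappa,\qquad \sup_{f\in\mathcal F}\|Mf\|_\infty\le C,\qquad \sup_x|M(x,x)-g|\le\varepsilon .
\end{equation}

\subsection*{The process}
Attach to each site in the support of $v$ an independent exponential clock of rate one, and reveal $\omega_x$ when the clock at $x$ rings. A state of the resulting Markov process consists of the set $S$ of unrevealed sites and the values revealed so far. To a state we associate
\begin{gather*}
G=(H_0+V\one_{S^c}-gv^2\one_S-z)^{-1},\\
a(f)=\|v\one_SGf\|^2,\qquad D(f,h)=f\cdot(G-M)h .
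\end{gather*}
Initially $G=M$, and after finitely many jumps $G=R$. Put
\[
\Phi=\sum_{f\in\mathcal F}a(f)^m,\qquad \Psi=\sum_{f,h\in\mathcal F}|D(f,h)|^{4m}.
\]
Call a state \emph{good} if $\Phi\le\varepsilon^m$ and $\Psi\le\varepsilon^{4m}$. The initial state is good by \eqref{eq:initial}. It is enough to show that, with high probability, the process never leaves the good states.

In a good state we have $|G(w,w)-g|\le2\varepsilon$, $a(\delta_w)\le\varepsilon$ and $\|Gf\|_\infty\le C$ for all $w$ and all $f\in\mathcal F$. Revealing $w\in S$ changes the potential at $w$ by $U=v_w\omega_w+gv_w^2$. Hence $Gf$ is replaced by
\begin{equation}\label{eq:jump}
Gf-\tau\,(Gf)(w)\,G\delta_w,\qquad \tau=\frac{U}{1+UG(w,w)} .
\end{equation}
By \eqref{eq:trunc}, $\tau=U-U^2G(w,w)+O(|U|^3)$, and so the expectation $\EE_w$ over $\omega_w$ satisfies $\EE_w\tau=v_w^2(g-G(w,w))+O(v_w^3)$. Thus
\begin{equation}\label{eq:tau}
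|\EE_w\tau|\le C\varepsilon v_w^2,\qquad \EE_w|\tau|^k\le Cv_w^k\quad(2\le k\le4m).
\end{equation}
Let $\mathcal L$ be the generator of the process: $\mathcal LF$ is the sum over $w\in S$ of the expected change of $F$ when $w$ is revealed. We use the following inequality, valid in any Hilbert space:
\begin{equation}\label{eq:taylor}
\|y+\zeta\|^{2k}\le\|y\|^{2k}+2k\|y\|^{2k-2}\re\langle y,\zeta\rangle+C_k\big(\|y\|^{2k-2}\|\zeta\|^2+\|\zeta\|^{2k}\big).
\end{equation}

\subsection*{Decay of the absorbed flux}
We claim that in a good state
\begin{equation}\label{eq:lyapunov}
\mathcal L\,a(f)^m\le-\tfrac12a(f)^m,\qquad f\in\mathcal F .
\end{equation}
Let $y=v\one_SGf$ and $a=\|y\|^2$. When $w$ is revealed, $y$ becomes $y^w+\zeta^w$, where
\[
y^w=\one_{S\setminus\{w\}}\,y,\qquad \zeta^w=-\tau\,(Gf)(w)\,v\one_{S\setminus\{w\}}G\delta_w .
\]
Deleting the site gives $\|y^w\|^{2m}\le a^m-a^{m-1}|y(w)|^2$. By \eqref{eq:tau} and $a(\delta_w)\le\varepsilon$,
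\[
\EE_w\big(a^{m-1}\|\zeta^w\|^2+\|\zeta^w\|^{2m}\big)\le C\varepsilon\,a^{m-1}|y(w)|^2 .
\]
For the linear term let $B=v\one_SGv\one_S$. By \eqref{eq:tau} and the symmetry of $G$,
\[
|\EE_w\langle y^w,\zeta^w\rangle|\le C\varepsilon\,|y(w)|\,\big|(B\bar y)(w)-B(w,w)\bar y(w)\big| .
\]
Lemma \ref{lem:dissipative} gives $\|B\|\le K$, so the sum of the right side over $w$ is at most $C\varepsilon a$. Summing \eqref{eq:taylor} over $w$, we obtain $\mathcal La^m\le(-1+C\varepsilon)a^m$, which proves \eqref{eq:lyapunov}.

\subsection*{Control of the matrix elements}
Let $f,h\in\mathcal F$, $D=D(f,h)$ and $b=(a(f)a(h))^{1/4}$. By \eqref{eq:jump}, revealing $w$ changes $D$ by $-\tau(Gf)(w)(Gh)(w)$. In a good state,
\begin{align*}
\sum_{w\in S}v_w^2|(Gf)(w)(Gh)(w)|&\le b^2,\\
\sum_{w\in S}v_w^2|(Gf)(w)(Gh)(w)|^2&\le C\min(a(f),a(h))\le Cb^2 .
\end{align*}
Since $|D|\le1$, the bounds \eqref{eq:tau} and \eqref{eq:taylor} give
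\[
\mathcal L|D|^{4m}\le C\big(|D|^{4m-2}b^2+b^{4m}\big).
\]
We have $\sum_{f,h}b^{4m}=\Phi^2$. By H\"older's inequality, the sum of the right side over $f,h\in\mathcal F$ is at most $C\Phi^{1/m}$.

\subsection*{Conclusion}
Let $t_*$ be the first time at which the state is not good. Each $a(f)$ and $D(f,h)$ is a bounded function of the state, and there are finitely many clocks. We may therefore apply Dynkin's formula to each term and then sum. From \eqref{eq:lyapunov} and \eqref{eq:initial},
\[
\EE\big[e^{(t\wedge t_*)/2}\,\Phi_{t\wedge t_*}\big]\le C\kappa .
\]
Hence, by Jensen's inequality,
\[
\EE\,\Psi_{t\wedge t_*}\le C\int_0^t\EE\big[\one_{s<t_*}\Phi_s^{1/m}\big]\,ds\le C\kappa^{1/m}.
\]
Markov's inequality yields $\PP(t_*<\infty)\le C\kappa\varepsilon^{-m}+C\kappa^{1/m}\varepsilon^{-4m}$, which is less than $\varepsilon/2$ for small $\kappa$. If $t_*=\infty$, the final state is good, and this gives \eqref{eq:conclusion}. \hfill$\Box$

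\section{Applications}

Complex conjugation exchanges $W_+$ and $W_-$, so we only consider $W_+$. By the Kato--Rosenblum theorem and the chain rule \cite{RS}, neither existence nor completeness is affected by changing finitely many $\omega_x$. Both events are measurable, the second being described by $\|W_+^*\delta_x\|=\|P_{\rm ac}(H)\delta_x\|$ for all $x$. Hence each has probability zero or one.

For $\phi,\psi\in\ell^2$, let $\rho(\phi,\psi)$ be the density of the absolutely continuous part of the measure $\langle\phi,\one_{(\cdot)}(H)\psi\rangle$, and let $\rho(\phi)=\rho(\phi,\phi)$. Define $\rho_0$ in the same way for $H_0$. Recall that $\langle\phi,R(E+i0)\psi\rangle$ exists and is finite for almost every $E$, and that
\begin{equation}\label{eq:stone}
2\pi i\,\rho(\phi,\psi)(E)=\langle\phi,R(E+i0)\psi\rangle-\overline{\langle\psi,R(E+i0)\phi\rangle}.
\end{equation}
Since $V$ is compact, these densities vanish outside $[0,2d]$. We use Fubini's theorem in $(\omega,E)$ without further comment.

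If $2<q<2d$, we fix $r$ with $\frac{2d}{d-1}<r<\frac{2q}{q-2}$. By the inequalities of H\"older and Young,
\begin{equation}\label{eq:young}
\|vu\|\le\|v\|_q\|u\|_r,\qquad \sum_x\|vR_0\delta_x\|^{2m}\le\big(\|v\|_q\|R_0\delta_0\|_r\big)^{2m}
\end{equation}
for all sufficiently large $m$.

\subsection{Existence of wave operators}

\begin{proof}[Proof of Theorem \ref{thm:existence}(1)]
We may assume $q>2$. Let $\hat f$ be smooth and supported where $\nabla p\neq0$ and the level sets of $p$ have non-zero Gaussian curvature. This is an open set of full measure, so such $f$ are dense in $\ell^2$. It suffices to prove that $\phi_T=e^{iTH}f_T$ converges almost surely as $T\to\infty$. Since $\|Vf_t\|\to0$, we may restrict to $T\in\N$.

Lemma \ref{lem:pointwise} applies to $f$ and $\bar f$ with $\alpha=(d-1)/2$. As $\overline{f_T}=(\bar f)_{-T}$, there is $c>0$ such that
\begin{equation}\label{eq:outgoing}
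\|R_0(z)f_T\|_r\lesssim T^{-3c},\qquad \|R_0(z)\overline{f_T}\|_r\lesssim1 .
\end{equation}
We claim that for almost every $(\omega,E)$ with $E\in(0,2d)$,
\begin{equation}\label{eq:key}
|\langle f_T,(R-R_0)(E+i0)f_{T'}\rangle|\le C(\omega,E)\,T^{c}\,T'^{-2c},\qquad T,T'\in\N .
\end{equation}

Fix $E$ as in Lemma \ref{lem:green}, a number $\varepsilon>0$, and $m$ with $2mc>1$ for which \eqref{eq:young} holds. Let $V'=V\one_{|x|\le N}$, and let $R'$ be the resolvent of $H-V'$. Consider the family of vectors
\[
\lambda T^{2c}f_T,\qquad \lambda T^{-c}\overline{f_T},\qquad T\in\N .
\]
If $N$ is large and $\lambda$ is small, then by \eqref{eq:young} and \eqref{eq:outgoing} the $R_0$ version of Theorem \ref{thm:resolvent} applies to this family and the envelope $v\one_{|x|>N}$, at every $z=E+i/k$, $k\in\N$. With probability at least $1-\varepsilon$, its conclusion holds for infinitely many $k$, and hence for the boundary values. On this event, \eqref{eq:key} holds with $R'$ in place of $R$, and
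\[
|(R'(E+i0)f_T)(x)|\lesssim T^{-2c},\qquad |(R'(E+i0)\overline{f_T})(x)|\lesssim T^{c}.
\]
Now $R=R'-R'(V'-V'RV')R'$, and the middle factor is a finite matrix with finite boundary values. This gives \eqref{eq:key} on the same event. Since $\varepsilon$ is arbitrary, the claim follows.

Fix $\omega$ such that \eqref{eq:key} holds for almost every $E$. We have $\rho(\phi_T,\phi_{T'})=e^{i(T'-T)E}\rho(f_T,f_{T'})$, and the same expression with $\rho_0$ equals $\rho_0(f)$. By \eqref{eq:stone} and \eqref{eq:key}, for almost every $E$,
\[
\rho(\phi_T,\phi_{T'})=\rho_0(f)+O(T^{-c}),\qquad T\le T'\le2T .
\]
In particular, $\rho(\phi_T-\phi_{T'})=O(T^{-c})$ in this range. The triangle inequality for $\rho^{1/2}$ and dyadic summation extend this to all $T'\ge T$.

Moreover, $\rho(\phi_T)\to\rho_0(f)$ almost everywhere, while $\int\rho(\phi_T)\le\|f\|^2=\int\rho_0(f)$. By the lemmas of Fatou and Scheff\'e, the convergence holds in $L^1$, and the singular component of $\phi_T$ tends to zero in norm. The functions $\rho(\phi_T-\phi_{T'})\le2\rho(\phi_T)+2\rho(\phi_{T'})$ are therefore uniformly integrable, and their integrals tend to zero. Hence $(\phi_T)$ is a Cauchy sequence.
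\end{proof}

\subsection{Failure of existence}

The example is a homogeneous medium on each of a sequence of scales. To analyse one scale we use the argument of Black--Drogin--Hern\'andez \cite{BDH}, which we reproduce in the form needed.

\begin{proof}[Proof of Theorem \ref{thm:existence}(2)]
Let $\lambda_n=2^{-n^2}$ and $r_n=n\lambda_n^{-2}$. Put $v_0=0$ and $v_x=\lambda_n$ for $r_{n-1}<|x|\le r_n$, $n\ge1$. Then $v\in\ell^q$ for all $q>2d$. For large $n$ write $\lambda=\lambda_n$ and $\Lambda=\{|x|\le r_n\}$. For $z=E+i\eta$ with $E\in J=[1/3,1/2]$ and $\lambda^2\le\eta\le1$, let
\[
G=(H_0+\lambda\omega\one_\Lambda-g\lambda^2\one_{\Lambda^c}-z)^{-1},\qquad M_\lambda=R_0(z+g\lambda^2),
\]
and $\Delta=\max_{x\in\Lambda}(\EE|G(x,x)-g|^2)^{1/2}$. Gaussian integration by parts gives $\EE G-M_\lambda=\lambda^2M_\lambda\EE[(\operatorname{diag}G-g)\one_\Lambda G]$. Hence
\begin{equation}\label{eq:ibp}
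|h\cdot(\EE G-M_\lambda)f|\le\lambda^2\Delta\,\|M_\lambda h\|\,(\EE\|Gf\|^2)^{1/2}.
\end{equation}

\emph{Step 1: $\Delta$ is small.} Let $\eta'=\max(\eta,\lambda^{2-1/30})$, $z'=E+i\eta'$ and $B=|R_0(z')|^{1/2}$. By \eqref{eq:holder} and \eqref{eq:dyadic},
\[
\|B\|^2\le1/\eta',\qquad \|B\delta_0\|^2\lesssim|\log\lambda|,\qquad \|B\|_{\ell^2\to\ell^4}^2\lesssim\lambda^{-2/3}.
\]
By \eqref{eq:khintchine}, $\|B\lambda\omega\one_\Lambda B\|\le1/4$ outside an event of probability $O(\lambda^{100})$. Let $G'$ be the resolvent at $z'$ with the same potential as $G$. Outside this event, $G'=BX'B$ with $\|X'\|\le2$. The identity
\[
G=G'+(z-z')G'^2+(z-z')^2G'GG'
\]
then gives $G=BXB$ with $\|X\|\lesssim\eta'/\eta\le\lambda^{-1/30}$. By the Gaussian Poincar\'e inequality,
\[
\operatorname{Var}G(x,x)\le\lambda^2\,\EE\|G\delta_x\|_4^4\lesssim\lambda^{1/2}.
\]
Also $|M_\lambda(x,x)-g|\lesssim\lambda^{2/7}$ by \eqref{eq:holder}, and $\eta\|G\delta_x\|^2\le\im G(x,x)$, and likewise for $M_\lambda$. If $\eta\ge\lambda^2/\theta$, then \eqref{eq:ibp} with $f=h=\delta_x$ yields
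\[
\Delta\le C\lambda^{1/4}+C\theta\Delta(1+\Delta)^{1/2}.
\]
Fix $\theta>0$ small. Since $\Delta$ is continuous in $\eta$, and $\Delta\le2$ at $\eta=1$, we conclude that $\Delta\lesssim\lambda^{1/4}$ for $\lambda^2/\theta\le\eta\le1$.

\emph{Step 2: contradiction.} Suppose that $W_+$ exists almost surely. Let $\eta=\lambda^2/\theta$, $T=1/\eta$ and $f=\chi(H_0)\delta_0$, and write $[u]^2=\eta\,\EE\int_J\|u\|^2dE$. As $n\to\infty$, we have $\EE\sup_{t\ge0}\|e^{-itH}f_T-f_{T+t}\|^2\to0$. Thus $[Rf_T-R_0f_T]\to0$ by Plancherel's theorem.

Up to rapidly decaying errors, $f_t$ is supported in $2ct\le|x|\le Ct$. Let $\psi$ be a cutoff with Lipschitz constant $O(\eta)$, equal to one for $cT\le|x|\le r_n/2$ and supported in $cT/2\le|x|\le r_n$. On its support $v=\lambda$, so
\[
\psi Rf_T=G\big(\psi f_T+[H_0,\psi]Rf_T\big).
\]
Since $\eta r_n\to\infty$, the part of $R_0f_T$ within distance one of $\{\psi\ne1\}$ tends to zero in $[\,\cdot\,]$. The same then holds for $Rf_T$. Using $\|G\|\le1/\eta$, $\|[H_0,\psi]\|\lesssim\eta$ and the rapid decay of $(1-\psi)f_T$, we obtain $[Gf_T-R_0f_T]\to0$.

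By \eqref{eq:ibp} and Step 1, it follows that $[(M_\lambda-R_0)f_T]\to0$. But the symbol of $M_\lambda-R_0=g\lambda^2M_\lambda R_0$ has modulus $\gtrsim\theta/\eta$ where $|p-E|\le\eta$. Hence $[(M_\lambda-R_0)f_T]\gtrsim\theta$, a contradiction. The zero--one law finishes the proof.
\end{proof}

\subsection{A random waveguide}

\begin{proof}[Proof of Theorem \ref{thm:incomplete}]
We may assume $d+1<q<2d$, so that existence follows from Theorem \ref{thm:existence}.

\emph{Step 1: the envelope.} Write $x=(x_1,y)$ and $n=d-1$. Fix $0<\beta<1/22$ with $q(1-10\beta)>d+1$. For a large parameter $L$, define functions of $x_1$ by
\[
\varrho=(L^2+x_1^2)^{1/2},\qquad a=\varrho^{1/2-\beta},\qquad b=\varrho^{-4\beta}.
\]
The tube and its wall are
\[
\mathcal T=\{|y|_\infty\le a\},\qquad \mathcal W=\{(1-2b)a\le|y|_\infty\le a\}.
\]
Their cross sections have $O(a^n)$ and $O(ba^n)$ points. Put
\[
v^2=(ab)^{-2}=\varrho^{-1+10\beta}\ \text{ on }\mathcal W,\qquad v^2=\varrho^{-1-\beta}\ \text{ on }\mathcal T\setminus\mathcal W,
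\]
and $v=0$ elsewhere. Then $\|v\|_q^q\lesssim\sum_{x_1}\varrho^{n/2-q(1-10\beta)/2}$, which tends to zero as $L\to\infty$.

\emph{Step 2: a guided mode.} Let $E=1-\cos k$ with $k\in[\pi/4,\pi/3]$, and let $c=\sin k$ and $\mu=n\pi^2/8$. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Define $u=e^{ikx_1}F$, where
\begin{gather*}
F=a^{-n/2}e^{i\Theta}\varphi(x_1,y/a),\qquad \Theta=\frac{c\,a'}{2a}|y|^2-\frac\mu c\int_0^{x_1}a^{-2},\\
\varphi(x_1,Y)=\prod_{j=1}^n\cos\Big(\frac{\pi Y_j}2\Big)\,\zeta\Big(\frac{1-|Y_j|}{b}\Big).
\end{gather*}
Each derivative of $F$ in $x_1$ costs a factor $O(\varrho^{-1+4\beta})$, and each derivative in $y$ costs $O(\varrho^{-1/2+5\beta})$. By Taylor's formula,
\[
e^{-ikx_1}(H_0-E)u=-\big(ic\,\partial_1+\tfrac12\Delta_y\big)F+O(a^{-n/2}\varrho^{-2+20\beta}).
\]
A direct computation shows that $(ic\,\partial_1+\frac12\Delta_y)F$ equals
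\[
a^{-n/2}e^{i\Theta}\Big[a^{-2}\big(\tfrac12\Delta_Y+\mu\big)\varphi+ic\,\partial_1\varphi-\tfrac12c^2aa''|Y|^2\varphi\Big].
\]
The first two terms in the bracket are supported in $\mathcal W$ and are $O(a^{-2}b^{-1})$. The third is $O(\varrho^{-1-2\beta})$. Thus
\[
|(H_0-E)u|\lesssim a^{-n/2}\big(\varrho^{-1-2\beta}\one_{\mathcal T}+a^{-2}b^{-1}\one_{\mathcal W}\big).
\]
Moreover $|u|\lesssim a^{-n/2}b$ on $\mathcal W$. Since $ba^{-2}=\varrho^{-1-2\beta}$, we find
\begin{equation}\label{eq:quasimode}
\|vu\|^2+\|v^{-1}(H_0-E)u\|^2\lesssim\sum_{x_1}\varrho^{-1-\beta}\lesssim L^{-\beta},
\end{equation}
where the second norm is taken over $\mathcal T$.

\emph{Step 3: a source and a detector.} Let $z=E+i\eta$ with $0<\eta\le L^{-2}$. The source is $h=[H_0,\one_{x_1\ge0}]u$. It is supported in the finite set $\Lambda=\mathcal T\cap\{x_1\in\{-1,0\}\}$, and as $L\to\infty$,
\begin{equation}\label{eq:flux}
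\langle u,h\rangle=i\im\sum_y\overline{u(0,y)}\,u(-1,y)=-ic+o(1).
\end{equation}
Let $\chi_+=\one_{x_1\ge0}\,e^{-\eta x_1/c}$. For $x_1\ge1$ we have
\[
[H_0,\chi_+]u=i\eta\chi_+u+O\big(\chi_+a^{-n/2}(\eta^2+\eta\varrho^{-1+4\beta})\big),
\]
and $\eta^j\chi_+\lesssim\varrho^{-j}$. For $x_1\le0$, the commutator equals $h+O(\eta a^{-n/2}\one_{x_1=0})$. All these errors are supported in $\mathcal T$ and are $O(a^{-n/2}\varrho^{-1-2\beta})$. With \eqref{eq:quasimode} we get
\[
(H_0-gv^2-z)\chi_+u=h+vr_+,\qquad \|r_+\|^2\lesssim L^{-\beta}.
\]
Next let $\chi_-=1-\zeta(\eta|x_1|)$. The detector is $f=[H_0,\chi_-]u+i\eta\chi_-u$. It is supported in $\mathcal T$, satisfies $\|f\|^2\lesssim\eta$, and
\[
(H_0-\bar gv^2-\bar z)\chi_-u=f+vr_-,\qquad \|r_-\|^2\lesssim L^{-\beta}.
\]
In other words,
\begin{equation}\label{eq:Mh}
Mh=\chi_+u-Mvr_+,\qquad M\bar f=\chi_-\bar u-Mv\bar r_- .
\end{equation}

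By Lemma \ref{lem:green}, there are $K$ and a set $I$ of positive measure of energies as above, both independent of $L$, such that $\|R_0\delta_0\|_r\le K$ and $\im g\ge1/K$ for $E\in I$ and all $\eta\le1$. Let $E\in I$ and $L\to\infty$. By \eqref{eq:young}, the sum in \eqref{eq:sites} tends to zero. By Lemma \ref{lem:dissipative}, $\|vMv\|\le K$ and $\|Mv\|_{\ell^2\to\ell^\infty}\to0$. Hence \eqref{eq:quasimode} and \eqref{eq:Mh} show that the pair $h,\bar f$ satisfies \eqref{eq:tests}. Also, by \eqref{eq:flux},
\[
\langle f,Mh\rangle=\langle u,h\rangle-\langle r_-,vMh\rangle=-ic+o(1).
\]
All of this is uniform in $E$ and $\eta$. Fix $L$ large and apply Theorem \ref{thm:resolvent} with $\varepsilon=1/4$. With probability at least $3/4$ we have $|\langle f,Rh\rangle|\ge1/4$. Consequently, there is $c_0>0$ such that
\begin{equation}\label{eq:trapped}
\PP\Big(\max_{x\in\Lambda}\eta\,\|\one_{\mathcal T}R(E+i\eta)\delta_x\|^2\ge c_0\Big)\ge\frac34,\qquad E\in I,\quad 0<\eta\le L^{-2}.
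\end{equation}

\emph{Step 4: incompleteness.} Suppose that $W_+$ is complete for a given $\omega$. Write $\delta_x=W_+\psi+\phi$ with $\phi$ in the singular subspace. Then $\eta\|R(E+i\eta)\phi\|^2\to0$ for almost every $E$. By Plancherel's theorem,
\[
\int\eta\,\|\one_{\mathcal T}R(E+i\eta)W_+\psi\|^2dE=2\pi\eta\int_0^\infty e^{-2\eta t}\|\one_{\mathcal T}e^{-itH}W_+\psi\|^2dt .
\]
This tends to zero with $\eta$, because $\|\one_{\mathcal T}\psi_t\|\to0$. To see the latter, we may assume that $\hat\psi$ is smooth and $\sin\xi_2\neq0$ on its support. Then $\psi_t$ is concentrated where $|x_2|\sim|x|\sim t$, and this region misses $\mathcal T$ for large $t$.

Thus completeness implies that the maximum in \eqref{eq:trapped} tends to zero in measure on $I$. By \eqref{eq:trapped} this cannot hold almost surely. By the zero--one law, $W_+$ is almost surely incomplete.
\end{proof}

\subsection{Completeness}

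Here the Born series converges at almost every energy. We follow the scheme of Bourgain \cite{B1,B2}, with \eqref{eq:averaged} in place of the Stein--Tomas inequality and, as in \cite{BDH}, with \eqref{eq:khintchine} in place of entropy bounds.

\begin{proof}[Proof of Theorem \ref{thm:complete}]
In case (1), existence is Theorem \ref{thm:existence}. In case (2) it follows from Cook's criterion, since $\|Vf_t\|\le\|V\|_2\|f_t\|_\infty\lesssim t^{-3/2}$ for a dense set of $f$. In that case we put $v=|V|^{1/2}$.

Let $\Lambda_0=\{v>1\}$ and $\Lambda_j=\{2^{-j}<v\le2^{1-j}\}$ for $j\ge1$, so that $\#\Lambda_j\lesssim2^{jq}$. Put $V_j=V\one_{\Lambda_j}$ and $s_j=2^{-28j}$. For $E$ in an admissible interval $J$ and finitely supported $h$, let
\[
\|h\|_*=\sup_{0<s\le1}\|P_sh\|,\qquad \beta_j=\sup_{0<s,s'\le1}\|P_sV_jP_{s'}\| .
\]
By \eqref{eq:holder} and the invertibility of $P_1$,
\begin{equation}\label{eq:star}
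\|h\|\lesssim\|h\|_*\lesssim\|h\|_1,\qquad \|V_ju\|_*\lesssim\beta_j\|\one_{\Lambda_j}u\| .
\end{equation}

\emph{Step 1: $\sum_jj^2\beta_j<\infty$ for almost every $(\omega,E)$.} Since $q<d+1$, the estimate \eqref{eq:averaged} gives $c>0$ such that, for almost every $E$,
\[
\sup_s\|P_sv\one_{\Lambda_j}\|\le C(E)\,2^{-cj}.
\]
In case (2) this already proves the claim. In case (1), note that by \eqref{eq:holder} we have $\|\one_{\Lambda_j}(P_s^2-P_{s_j}^2)\one_{\Lambda_j}\|\lesssim1$ for $s\le s_j$. Hence $\beta_j\lesssim\sum\|P_sV_jP_{s'}\|$, where the sum is over the $O(j^2)$ dyadic pairs $s,s'\in[s_j,1]$. By symmetrization and \eqref{eq:khintchine}, each term has expectation at most
\[
C(E)\,j^{1/2}\,2^{-cj}\;\EE\max_{x\in\Lambda_j}|\omega_x|\le C'(E)\,2^{-cj/2}.
\]
The claim follows.

\emph{Step 2: reduction to a finitely supported source.} Fix $x$, and let $z=E+i\eta$ with $0<\eta\le1$. If $1\le j\le l$ and $h$ is supported in $\{x\}\cup\Lambda_0\cup\dots\cup\Lambda_l$, then
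\begin{equation}\label{eq:born}
\|V_jR_0(z)h\|_*\lesssim l\,\beta_j\|h\|_* .
\end{equation}
Indeed, by \eqref{eq:holder} and \eqref{eq:star}, we may replace $\eta$ by $\max(\eta,s_l)$ with an error $O(\beta_j\|h\|)$. Then \eqref{eq:dyadic} gives $R_0(z)=\sum_sP_sBP_s$ with $O(l)$ terms, where $B$ is a function of $H_0$ with $\|B\|\lesssim1$.

Now let $u=R(z)\delta_x$ and $h_N=\delta_x-\sum_{j\le N}V_ju$, so that
\[
u=R_0h_N-\sum_{k>N}R_0V_ku .
\]
The quantity $X_N=\sum_{j>N}j\|V_ju\|_*$ is finite by \eqref{eq:star} and Step 1. By \eqref{eq:born} with $l=j$ or $l=\max(j,k)\le jk$,
\[
X_N\le C\sum_{j>N}j^2\beta_j\,\big(\|h_N\|_*+X_N\big).
\]
Thus $X_{N_0}\le\|h_{N_0}\|_*$ for some $N_0=N_0(\omega,E)$. For almost every $E$, each of the finitely many entries of $h_{N_0}$ has a limit as $\eta\to0$. Since $\eta^{1/2}\|R_0(z)h\|=\|P_\eta h\|$, we obtain
\begin{equation}\label{eq:tail}
\sup_{0<\eta\le1}\eta^{1/2}\|R(z)\delta_x-R_0(z)h_N\|\le\frac{C(\omega,E)}N,\qquad N\ge N_0 .
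\end{equation}

\emph{Step 3: conclusion.} Fix $\omega$ such that $W_+$ exists and \eqref{eq:tail} holds for all $x$ and almost every $E\in(0,2d)$. Let $\phi$ be in the absolutely continuous subspace and orthogonal to the range of $W_+$. Put
\[
\Psi^y_\eta(E)=\frac\eta\pi\langle R(z)\phi,R_0(z)\delta_y\rangle .
\]
This function is dominated by the Poisson integral of $\rho(\phi)+\rho_0(\delta_y)$, so the family $(\Psi_\eta^y)_{\eta\le1}$ is relatively weakly compact in $L^1(\R)$. For $s\in\R$,
\[
\int e^{isE}\Psi_\eta^y\,dE=2\eta\int_{\max(0,-s)}^\infty e^{-\eta(2t+s)}\langle e^{-isH}\phi,e^{itH}e^{-itH_0}\delta_y\rangle\,dt ,
\]
which tends to $\langle e^{-isH}\phi,W_+\delta_y\rangle=0$. Hence $\Psi_\eta^y\to0$ weakly in $L^1$.

Let $\eta\to0$ along a sequence. Let $I\subset(0,2d)$ be a measurable set on which $N_0$ and $C(\omega,E)$ are bounded and each $h_N$ converges uniformly to a bounded limit. Then
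\[
\frac\eta\pi\int_I\langle R(z)\phi,R_0(z)h_N\rangle\,dE=\sum_y\int_Ih_N(y)\,\Psi_\eta^y\,dE\to0 .
\]
On the other hand, $\frac\eta\pi\langle R(z)\phi,R(z)\delta_x\rangle\to\rho(\phi,\delta_x)$ in $L^1$. By \eqref{eq:tail} and the Cauchy--Schwarz inequality, $\int_I\rho(\phi,\delta_x)\,dE=O(1/N)$ for all large $N$, so this integral vanishes. The same applies to every measurable subset of $I$, and by Egorov's theorem such sets exhaust $(0,2d)$ up to a null set. Therefore $\langle\phi,\delta_x\rangle=\int\rho(\phi,\delta_x)\,dE=0$ for every $x$, and $\phi=0$.
\end{proof}

\end{document}
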